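\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Kir}{Kir}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\go}{G^{(0)}}
\newcommand{\inv}{^{-1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\Ot}{\mathcal{O}_2}
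\newcommand{\OG}{\mathcal{O}_G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Classification in the Brauer semigroup]{A classification theorem for
the Brauer semigroup of a groupoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a second countable locally compact Hausdorff groupoid with a Haar
system. We construct an action $\OG$ of $G$ on the trivial bundle with fibre
$\Oi$. We show that two nuclear amenable $G$-dynamical systems have the same
product with $\OG$ in the Brauer semigroup if and only if they are
ideal-related $KK^G$-equivalent. In particular, the Kirchberg--Phillips
theorem holds for groupoid actions. We deduce a Dixmier--Douady theorem for
amenable groupoids whose isotropy groups have no nontrivial compact subgroups.
For example, the actions of an amenable principal \'etale groupoid on locally
trivial bundles with fibre a stable Kirchberg algebra $D$ are classified by
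$[BG,B\Aut(D)]$.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a second countable locally compact Hausdorff space. In \cite{DD},
Dixmier and Douady classified the locally trivial bundles of compact operators
over $T$ by $H^3(T;\mathbb{Z})$. The equivariant Brauer group of \cite{CKRW}
was introduced to carry this classification over to group actions. In
\cite{KMRW} it was extended to a Brauer group $\Br(G)$ for a groupoid $G$ and
described in terms of groupoid extensions. Following \cite{aHRW}, Brown and
Goehle \cite{BG} removed the continuous trace hypothesis. Their Brauer
semigroup $S(G)$ consists of the equivariant Morita equivalence classes of all
separable $G$-dynamical systems, and they proved that it depends only on the
equivalence class of $G$. This leaves the question that the Brauer group was
built to answer: when do two systems define the same element?

For purely infinite algebras there are answers when $G$ is a space or a group.
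For a space one has Kirchberg's classification of nuclear $\Oi$-stable algebras
by ideal-related $KK$-theory \cite{Kir,Gab2}, which extends the
Kirchberg--Phillips theorem \cite{Phi}. Dadarlat and Pennig \cite{DP} showed
that bundles of stabilized strongly self-absorbing algebras are classified by a
generalized cohomology theory. For a group, Gabe and Szab\'o \cite{GS}
classified the amenable, isometrically shift-absorbing actions on Kirchberg
algebras by $KK^G$, and Pagliero and Szab\'o \cite{PS} treated equivariantly
$\Ot$-stable actions on nonsimple algebras. Combined with Meyer's work
\cite{Mey}, the theorem of \cite{GS} classifies outer actions of torsion-free
amenable discrete groups by bundles over the classifying space. This had been
conjectured by Izumi; see \cite{IM}.

Our aim is to prove such theorems for groupoids. We let $G$ be any second
countable locally compact Hausdorff groupoid with a Haar system and define a
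system $\OG$ whose underlying algebra is $C_0(\go,\Oi)$. We show that for
nuclear amenable systems $A$ and $B$,
\[
[A][\OG]=[B][\OG]\ \text{in }S(G)\quad\Longleftrightarrow\quad
A,\,B\ \text{are ideal-related $KK^G$-equivalent}
\]
(Theorem~\ref{thm main}). We also characterize the nuclear amenable systems
with $[A][\OG]=[A]$, and show that every ideal-related $KK^G$-equivalence
between two of them comes from an equivariant imprimitivity bimodule. If $G$ is
amenable then so is every system, and the theorem applies to the whole nuclear
part of $S(G)$. For continuous fields of simple algebras the invariant is
Le~Gall's $KK^G$ \cite{LG}.

We then combine this with the generalized fixed point algebra of \cite{BG}.
Suppose $G$ is amenable and its isotropy groups have no nontrivial compact
subgroups. We show that an $\OG$-stable action on a continuous field of
Kirchberg algebras is determined by an associated field over the classifying
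space $BG$. Moreover, every locally trivial bundle of stable Kirchberg algebras
over $BG$ occurs (Theorem~\ref{thm DD}). Thus the quotient $G\backslash\go$,
which is useful only for proper groupoids, can be replaced by $BG$.

The strategy of proving existence and uniqueness theorems and then intertwining
is the usual one, and several ingredients are borrowed. The model action and
the idea of averaging by amenability and shift absorption come from \cite{GS}.
The use of properly infinite projections in relative commutants, the reindexing
argument, and the idea of compressing an infinite repeat come from
\cite{Gab1,Gab2}. Our uniqueness theorem rests on an index in the spirit of the
controlled $KK$-theory of \cite{WY}. A system for a groupoid does not sit
equivariantly inside its crossed product as it does for a group, so we need a
direct proof of the equivariant embedding theorem. We obtain one from a scaling
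element in the sense of Blackadar and Cuntz \cite{BC}.

Section~\ref{sec prelim} fixes notation and states the results we quote.
Section~\ref{sec approx} develops approximate intertwiners between
correspondences, and Section~\ref{sec induced} introduces induced
correspondences and $\OG$. The main theorem is stated and proved in
Section~\ref{sec main}, and Section~\ref{sec BG} treats the classifying space.
An appendix shows that for principal \'etale groupoids our absorption
hypothesis reduces to $\Oi$-stability of the algebra.

\section{Preliminaries}\label{sec prelim}

Throughout, $G$ is a second countable locally compact Hausdorff groupoid with
Haar system $\{\lambda^u\}$. Apart from multiplier algebras and algebras of
sequences, $C^*$-algebras are separable. Hilbert modules are countably
generated. A \emph{system} is a $G$-dynamical system $(A,\alpha)$ as in
\cite{BG}, and we usually drop $\alpha$ from the notation. Tensor products of
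systems are balanced over $\go$, so that $[A][B]=[A\otimes B]$ in $S(G)$.

\subsection{Correspondences}
Let $(A,\alpha)$ and $(B,\beta)$ be systems. A \emph{correspondence} from $A$
to $B$ is a Hilbert $B$-module $E$ with a nondegenerate $C_0(\go)$-linear
representation $A\to\Lc(E)$. It is the module of sections of an upper
semicontinuous bundle with fibres $E(u)$. It is a \emph{$G$-correspondence} if
it carries a continuous action $V_\gamma:E(s(\gamma))\to E(r(\gamma))$
compatible with $\alpha$ and $\beta$. We call $E$ \emph{proper} if $A$ acts by
compact operators. We write $E^\infty$ for the direct sum of countably many
copies of $E$. For an operator $T\in\Lc(E,F)$ between $G$-correspondences,
define $\delta(T)\in\Lc(r^*E,r^*F)$ by
\[
\delta(T)(\gamma):=V_\gamma T(s(\gamma))V_\gamma\inv-T(r(\gamma)).
\]

For an ideal $I$ of $A$, let $E[I]$ be the closed span of $\ip{E}{IE}$. We say
$E$ is \emph{subordinate} to $M$ if $E[I]\subset M[I]$ for all $I$. The space
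$\Prim A$ is the disjoint union of the spaces $\Prim A(u)$, and $G$ acts on it.
We say $A$ and $B$ are \emph{systems over $Y$} if $\Prim A$ and $\Prim B$ are
identified with a space $Y$ so that the maps to $\go$ and the actions agree. An
open set $U\subset Y$ then determines ideals $A_U$ and $B_U$. We call $E$
\emph{admissible} if $E[A_U]\subset B_U$ for all $U$, and \emph{tight} if
equality always holds. Properness, admissibility and tightness pass to interior
tensor products. If $Y=\go$, every correspondence is admissible.

\subsection{Kasparov theory}
A \emph{cycle} $(E_+,E_-,T)$ consists of two $G$-correspondences, whose left
actions are now allowed to be degenerate, and a contraction
$T\in\Lc(E_+,E_-)$. We require
\[
aT-Ta,\qquad a(1-T^*T),\qquad a(1-TT^*),\qquad c\,\delta(T)
\]
to be compact for $a\in A$ and $c\in r^*A$. The homotopy classes of cycles form
the group $KK^G(A,B)$ of \cite{LG}. For systems over $Y$, we define
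$KK^G(Y;A,B)$ in the same way using admissible cycles and homotopies, where
$B[0,1]_U:=B_U[0,1]$.

The construction of the Kasparov product in \cite{LG}, and the proofs of its
formal properties, use only operator homotopies and sums, submodules and tensor
products of the given modules. These operations preserve admissibility, so the
product is defined on the groups $KK^G(Y;\cdot,\cdot)$. By taking the product
with $1_A$ we may assume that a cycle or a homotopy is nondegenerate. A proper
admissible $G$-correspondence has a class $[E]:=[E,0,0]$, and the product of
$[E]$ and $[F]$ is $[E\otimes_BF]$. We say $A$ and $B$ are \emph{ideal-related
$KK^G$-equivalent} if they can be made systems over one space $Y$ so that
$KK^G(Y;A,B)$ has an invertible element.

\subsection{Results without a groupoid}
The first two parts of the next theorem are due to Kirchberg and to Kirchberg
and R\o rdam; see \cite[Theorems~B and~3.3]{Gab1}. The third is due to Cuntz.
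For it and the fourth, see \cite[Proposition~2.3 and Lemma~2.4]{BRR}.

\begin{thm}\label{thm quoted}
Let $A$ and $B$ be separable and nuclear, and let $C$ be any $C^*$-algebra.
\begin{enumerate}
\item Every homeomorphism $\Prim A\to\Prim B$ is induced by an isomorphism
$A\otimes\Ot\otimes\K\to B\otimes\Ot\otimes\K$.
\item Let $\phi:A\to C$ be a homomorphism and $\rho:A\to C$ completely
positive. Suppose $\rho(a)$ is in the ideal generated by $\phi(a)$ for all
$a\ge0$. Then $\rho$ is a point-norm limit of maps
$\sum_{i=1}^nc_i^*\phi(\cdot)c_i$.
\item If $C$ contains a full properly infinite projection, then every element
of $K_0(C)$ is the class of such a projection. Two such projections with the
same class are equivalent.
\item Let $u\in C$ be a unitary with trivial $K_1$-class. If $u$ commutes with
a projection $p$ such that $p$ and $1-p$ are full and properly infinite, then
$u$ is homotopic to $1$.
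\end{enumerate}
\end{thm}

We also use that $\Oi$-stability passes to stabilizations, hereditary
subalgebras, quotients, extensions and inductive limits \cite{TW}. The
multiplier algebra of an $\Oi$-stable algebra contains isometries
$s_1,s_2,\dots$ with orthogonal ranges that commute as nearly as we wish with a
given finite subset of the algebra.

\section{Approximate intertwiners}\label{sec approx}

Fix systems $A$ and $B$. Choose increasing finite self-adjoint sets $\Sigma_n$
whose union is dense in the unit ball of $A$. Choose increasing compact sets
$K_n$ whose interiors cover $G$. For an operator $T$ between
$G$-correspondences put
\[
d_n(T):=\max\Big\{\max_{a\in\Sigma_n}\|aT-Ta\|,\
\sup_{\gamma\in K_n}\|\delta(T)(\gamma)\|\Big\}.
\]
Then $d_n(T^*)=d_n(T)$ and $d_n(ST)\le d_n(S)\|T\|+\|S\|d_n(T)$.

As $h$ runs through an approximate unit of $\K(E)$, the compact operators
$[a,h]$ and $f\delta(h)$, for $a\in A$ and $f\in C_c(G)$, tend to $0$ strictly
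and hence weakly. Taking convex combinations, we get an increasing approximate
unit $(h_n)$ with $d_n(h_n)\to0$. We call it \emph{quasi-invariant}. The symbol
$(e_n)$ always denotes a quasi-invariant approximate unit of $A$.

\subsection{Approximate embeddings}
\begin{defn}
An \emph{approximate embedding} of $E$ in $F$ is a sequence of contractions
$S_i\in\Lc(E,F)$ such that $1-S_i^*S_i$, $\delta(S_i)$ and $aS_i-S_ia$, for
$a\in A$, tend to $0$ strongly. We write $E\prec F$ if one exists. We write
$E\prec_0F$ for the relation obtained by omitting the condition on $\delta$;
this makes sense for all correspondences.
\end{defn}

\begin{lem}\label{lem coeff}
Let $\Omega$ span a dense subspace of $E$, and let $w_i:\Omega\to F$ be maps.
Suppose that for $\xi,\eta\in\Omega$ and $a\in A+\mathbb{C}1$ we have
$\ip{w_i\xi}{aw_i\eta}\to\ip{\xi}{a\eta}$. Then $E\prec_0F$. If also
\[
\ip{(w_i\xi)(r(\gamma))}{V_\gamma(w_i\eta)(s(\gamma))}\to
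\ip{\xi(r(\gamma))}{V_\gamma\eta(s(\gamma))}
\]
uniformly on compact subsets of $G$, then $E\prec F$.
\end{lem}

\begin{proof}
Let $k=\sum_j\theta_{\xi_j,\eta_j}$ be a finite sum with $\xi_j\in\Omega$ and
$\|k\|<1$. Put $S=\sum_j\theta_{w_i\xi_j,\eta_j}$. As $i\to\infty$ we have
$S^*aS\to k^*ak$ in norm, so $\|S\|\le1$ eventually. In the second case also
$S^*V_\gamma S\to k^*V_\gamma k$ uniformly on compact sets. Letting $k\to1$
strictly and taking a diagonal sequence, we get contractions with
$S_n^*aS_n\to a$, and in the second case $S_n^*VS_n\to V$, strongly. Expanding
the inner products of $(aS_n-S_na)\xi$ and $(VS_n-S_nV)\xi$ with themselves
finishes the proof.
\end{proof}

\begin{lem}\label{lem basic}
\leavevmode
\begin{enumerate}
\item If $(S_i)$ is an approximate embedding of $E$ in $F$ and $T\in\K(N,E)$,
then $(S_iT)^*S_iT\to T^*T$ and $\limsup_id_n(S_iT)\le d_n(T)$.
\item The relation $\prec$ is transitive.
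\item Let $(w_i)$ be an approximate embedding of $N$ in $N'$, where these are
$G$-correspondences from $B$ to $B$. Then there is an approximate embedding
$(1\otimes w_i)$ of $E\otimes_BN$ in $E\otimes_BN'$ whose commutators with
$\Lc(E)\otimes1$ tend to $0$ strongly. The construction satisfies
$(1\otimes w_i)^*=1\otimes w_i^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) holds because a bounded strongly null sequence becomes norm null when
multiplied on the right by a compact operator. For (2), compose two approximate
embeddings and let the outer index grow fast enough.

For (3), take an adjointable isometry $W:E\to B^\infty$ and put
$1\otimes w:=(W\otimes1)^*w^\infty(W\otimes1)$. If $W\xi=(b_j)$ and
$\zeta\in N$, then $(w_ib_j\zeta-b_jw_i\zeta)_j\to0$, since each coordinate
tends to $0$ and the tails are uniformly small. Hence
\[
(1\otimes w_i)(\xi\otimes\zeta)-\xi\otimes w_i\zeta\to0 .
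\]
By density the same holds after pulling back along $r$ or $s$. All the
assertions can now be read off on elementary tensors.
\end{proof}

\begin{lem}\label{lem nuclear}
If $A$ is nuclear and $E$ is subordinate to $M$, then $E\prec_0M^\infty$. If
moreover $M$ is proper and $B$ is $\Oi$-stable, then $E\prec_0M$.
\end{lem}

\begin{proof}
Let $k\in\K(E)$ be a positive contraction. View $\rho(a)=kak$ and the action
$\phi$ on $M$ as maps into $\Lc(E\oplus M)$. Suppose $a\geq0$ generates the
ideal $I$. The ideal generated by $\phi(a)$ contains $\theta_{\xi b,\eta}$ for
all $b\in M[I]$, and so it contains $\rho(a)$. By Theorem~\ref{thm quoted}(2)
there is $S\in\Lc(E,M^n)$ with $S^*aS$ close to $kak$ on a given finite set.
Include $e_m^2$ and the elements $e_mae_m$ in that set, replace $S$ by $e_mS$,
and rescale. This makes $S$ a contraction. We thus get contractions with
$S_i^*aS_i\to a$ strongly. As in Lemma~\ref{lem coeff} the commutators tend to
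$0$ strongly, and then $S_i^*S_i\to1$ by nondegeneracy.

In the second case $\K(M)$ is $\Oi$-stable. We may therefore compose $S$ with a
row $(s_1,\dots,s_n)$ of isometries on $M$ that have orthogonal ranges and
almost commute with the finite set.
\end{proof}

\subsection{Sequences and limits}
For $G$-correspondences $E$ and $F$, consider the bounded sequences
$T_n\in\Lc(E,F)$ with $\lim_nd_j(T_n)=0$ for all $j$. Let $\cC(E,F)$ be their
quotient by the sequences with $\|T_na\|\to0$ for all $a\in A$. These spaces
form a $C^*$-category. The classes of sequences of compact operators form a
closed ideal $\cJ(E,F)$. We abbreviate $\cC(E,E)$ and $\cJ(E,E)$ to $\cC(E)$
and $\cJ(E)$. The sequence $(e_n)$ represents $1_E$, so $\cJ(E)=\cC(E)$ if $E$
is proper. Any sequence of contractions representing an isometry is an
approximate embedding.

The next lemma turns approximate data into a correspondence.

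\begin{lem}\label{lem limit}
Let $E$ be a $G$-correspondence and $T_n\in\K(E)$ contractions. Suppose that
for all $a\in\bigcup_j\Sigma_j$ the three sequences
\begin{equation}\label{eq summable}
d_n(T_n),\qquad\|(1-T_{n+1}^*T_{n+1})T_n\|,\qquad\|T_{n+1}(a-T_naT_n^*)\|
\end{equation}
are summable. Then there are a proper $G$-correspondence $L$, with a possibly
degenerate left action $\pi$, and contractions $\iota_n\in\K(E,L)$ such that
\begin{enumerate}
\item $\iota_{n+1}T_n=\iota_n$, $\|\iota_n^*\iota_n-T_n^*T_n\|\to0$, and
$\iota_n\iota_n^*\to1$ strongly;
\item $\iota_na\iota_n^*\to\pi(a)$ and $\pi(a)\iota_n-\iota_na\to0$ in norm;
\item the action of $\gamma$ on $L$ is the strong limit of
$\iota_nV_\gamma\iota_n^*$.
\end{enumerate}
In particular $L$ is subordinate to $E$.
\end{lem}

\begin{proof}
Put $T_{m,n}=T_{m-1}\cdots T_n$, and let $\epsilon_n$ be the second sequence in
\eqref{eq summable}. For $m>n$ we have
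$\|T_{m+1,n}^*T_{m+1,n}-T_{m,n}^*T_{m,n}\|\le\epsilon_{m-1}$. So
$Q_n=\lim_mT_{m,n}^*T_{m,n}$ exists and $\|Q_n-T_n^*T_n\|\to0$. Let $L$ be the
Hausdorff completion of the algebraic direct limit of the maps $T_n$ for the
inner product $\ip{\iota_n\xi}{\iota_n\eta}=\ip{\xi}{Q_n\eta}$. The map
$\iota_n=\iota_{n+1}T_n$ is compact, since $\iota_{n+1}$ is a bounded module
map, and $\iota_n^*\iota_n=Q_n$. For fixed $j$,
\begin{equation}\label{eq iota}
\iota_n^*\iota_j-T_{n,j}=(Q_n-1)T_{n,j}\to0 .
\end{equation}
Hence $\iota_n\iota_n^*\iota_j\to\iota_j$, which gives (1).

We have
$\iota_{n+1}a\iota_{n+1}^*-\iota_na\iota_n^*
=\iota_{n+2}T_{n+1}(a-T_naT_n^*)\iota_{n+1}^*$.
So $\pi(a)=\lim\iota_na\iota_n^*$ exists in $\K(L)$ for all $a$. Since
$\iota_naa^*\iota_n^*$ converges to a compact operator,
$(1-\iota_n\iota_n^*)\iota_na\to0$. Also $[a,Q_n]\to0$. Therefore
$\pi(a)\iota_n$, $\iota_naQ_n$, $\iota_nQ_na$ and $\iota_na$ differ by null
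sequences. This gives (2) and shows that $\pi$ is multiplicative.

Finally,
$\|\iota_{n+1}V_\gamma T_n-\iota_nV_\gamma\|\le\|\delta(T_n)(\gamma)\|$, and
this is summable uniformly on compact sets. With \eqref{eq iota}, it follows
that $\iota_nV_\gamma\iota_n^*\zeta(s(\gamma))$ converges uniformly on compact
sets for each $\zeta\in L$. The limit $V'_\gamma$ is therefore continuous, and
$\|V'_\gamma\iota_n-\iota_nV_\gamma\|\to0$. Apply this to the vectors
$\iota_j\xi=\iota_nT_{n,j}\xi$ and use that $\delta(Q_n)(\gamma)\to0$. We find
that $V'$ is multiplicative and compatible with $\pi$ and the inner product.
Units act trivially by (1).
\end{proof}

\section{Induced correspondences and the system $\OG$}\label{sec induced}

Let $M$ be a correspondence from $A$ to $B$. Let $\Lambda M$ be the completion
of the compactly supported sections in $s^*M$ for the inner product
\[
\ip{\xi}{\eta}(u):=\int_G\beta_\gamma(\ip{\xi(\gamma)}{\eta(\gamma)})
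\,d\lambda^u(\gamma).
\]
It is a $G$-correspondence under the operations
\[
(a\xi b)(\gamma):=\alpha_\gamma\inv(a(r(\gamma)))\,\xi(\gamma)\,
\beta_\gamma\inv(b(r(\gamma))),\qquad
(V_\gamma\xi)(\gamma'):=\xi(\gamma\inv\gamma').
\]
Operators in $\Lc(s^*M,s^*N)$ act pointwise from $\Lambda M$ to $\Lambda N$. In
particular $s^*A$ acts on $\Lambda M$, and $A$ acts through multipliers of
$s^*A$. Each $S\in\Lc(M,N)$ gives an operator $\Lambda S$ with
$\delta(\Lambda S)=0$. Put $L^2(G):=\Lambda C_0(\go)$. For a $G$-correspondence
$E$, applying $V_\gamma$ pointwise gives isomorphisms
\[
\Lambda E\cong L^2(G)\otimes E\cong\Lambda A\otimes_AE\cong
E\otimes_B\Lambda B .
\]

\begin{lem}\label{lem induced}
\leavevmode
\begin{enumerate}
\item $M\prec_0\Lambda M$.
\item If $(S_i)$ implements $M\prec_0N$, then $(\Lambda S_i)$ is an approximate
embedding whose commutators with $s^*A$ tend to $0$ strongly.
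\item If $A$ and $B$ are systems over $Y$ and $M$ is tight, then $\Lambda M$ is
tight.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), fix $\epsilon>0$ and finitely many $\xi,\eta\in M$ and
$a\in A+\mathbb{C}1$. By upper semicontinuity,
\[
\big\|\beta_\gamma\big(\ip{\xi(s(\gamma))}
{\alpha_\gamma\inv(a(r(\gamma)))\eta(s(\gamma))}\big)
-\ip{\xi}{a\eta}(r(\gamma))\big\|<\epsilon
\]
on a neighborhood of $\go$. Choose $\kappa\in C_c(G)$ supported there with
$\int|\kappa|^2d\lambda^u\le1$, and with equality wherever one of the
$\|\ip{\xi}{a\eta}(u)\|$ is at least $\epsilon$. Put
$(w\xi)(\gamma)=\kappa(\gamma)\xi(s(\gamma))$. Then
$\|\ip{w\xi}{aw\eta}-\ip{\xi}{a\eta}\|\le2\epsilon$, and Lemma~\ref{lem coeff}
applies.

Item (2) is clear for elementary tensors in $s^*A$ and $s^*M$ with compact
support, and follows in general by density.

For (3), let $y\in Y$ lie over $u$, and let $P_y\subset A$ and $Q_y\subset B$
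be the corresponding primitive ideals. If $a\in P_y$ and $r(\gamma)=u$, then
$\alpha_\gamma\inv(a(u))$ is in the image of $P_{\gamma\inv y}$. As $M$ is
admissible, the integrand of $\ip{\xi}{a\eta}(u)$ takes values in the image of
$Q_y$. So $(\Lambda M)[P_y]\subset Q_y$ for all $y$, and $\Lambda M$ is
admissible. It is tight by (1).
\end{proof}

\begin{defn}
A system $A$ is \emph{amenable} if there are $\xi_n$ in the unit ball of
$\Lambda A$ such that $\ip{\xi_n}{\xi_n}a\to a$ and $a\xi_n-\xi_na\to0$ for all
$a\in A$, and $V_\gamma\xi_n(s(\gamma))-\xi_n(r(\gamma))\to0$ uniformly on
compact sets. It is \emph{absorbing} if $A\cong A\otimes\Oi$ as a
$C^*$-algebra and $\Lambda A\prec A$.
\end{defn}

\begin{rmk}
The groupoid $G$ is amenable in the sense of \cite{AR} exactly when $C_0(\go)$
is amenable. Tensoring $\xi_n$ with a quasi-invariant approximate unit shows
that $A\otimes B$ is amenable whenever $A$ is. So every system for an amenable
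groupoid is amenable. For a group, our definition is the quasi-central
approximation property, which is equivalent to amenability of the action
\cite{OS}. The isometrically shift-absorbing actions of \cite{GS} are absorbing
by Lemma~\ref{lem coeff}.
\end{rmk}

Let $E$ be a $G$-correspondence from $A$ to $A$ with injective left action. Its
Fock module is $\cF=A\oplus E\oplus E^{\otimes2}\oplus\cdots$. The Toeplitz
algebra $\cT(E)\subset\Lc(\cF)$ is generated by $A$ and the creation operators
$s_\xi$. It is universal for Toeplitz representations \cite{Pim}, and it is a
system with $\gamma\cdot s_\xi=s_{V_\gamma\xi}$.

Suppose $E=E_0^\infty$, and let $\tau$ be the shift on the summands. For
$\zeta,\zeta'\in\cF$ of finite degree, $\eta,\eta'\in E$ and $x\in\cT(E)$,
\begin{equation}\label{eq shift}
\lim_m\,(s_\zeta s_{\tau^m\eta})^*\,x\,(s_{\zeta'}s_{\tau^m\eta'})
=\ip{\eta}{\ip{\zeta}{x\zeta'}\eta'}.
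\end{equation}
Indeed, equality holds if $\zeta$, $\zeta'$ and $x$ involve only the first $m$
summands.

\begin{lem}\label{lem Pimsner}
The inclusion $A\to\cT(E)$ is a $KK^G$-equivalence.
\end{lem}

\begin{proof}
We recall the proof in \cite{Pim}, all of which is equivariant. Let $P_0$ and
$P_+$ be the projections onto $A$ and $\cF_+=\cF\otimes_AE$. Then
$z=[\cF,\cF_+,P_+]\in KK^G(\cT(E),A)$ restricts to $1_A$. On
$\cF\otimes_A\cT(E)$ define representations by $\pi_t(a)=a\otimes1$ and
\[
\pi_t(s_\xi)=s_\xi P_+\otimes1+\cos t\,(s_\xi P_0\otimes1)+\sin t\,m_\xi .
\]
Here $m_\xi$ is left multiplication by $s_\xi$ on the summand
$A\otimes_A\cT(E)=\cT(E)$. The three terms have orthogonal ranges and the last
two are compact. For $0\le t\le\pi/2$ this is a homotopy from the product of
$z$ with the inclusion to the sum of $1_{\cT(E)}$ and a degenerate cycle.
\end{proof}

\begin{defn}
Let $\cH=L^2(G)^\infty$, and define $\OG:=\cT(\cH)$.
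\end{defn}

The module $L^2(G)$ is full, so if we forget the action then
$\cH\cong C_0(\go)^\infty$ \cite[Proposition~7.4]{Lan}. Thus
$\OG\cong C_0(\go,\Oi)$. For any system $A$, the algebra underlying
$A\otimes\OG$ is $A\otimes\Oi$, and both $A$ and $A\otimes\OG$ are systems over
$\Prim A$.

\begin{prop}\label{prop model}
For every system $A$, the system $A\otimes\OG$ is absorbing and ideal-related
$KK^G$-equivalent to $A$.
\end{prop}

\begin{proof}
Tensor the cycles and the homotopy of Lemma~\ref{lem Pimsner}, for $E=\cH$,
with $A$. They become admissible over $\Prim A$, which gives the equivalence.

For absorption it suffices to show $\Lambda\OG\prec\OG$ and then tensor with
$A$. Let $\OG$ act on the left of $\cF\otimes\OG$ through $\cF$. The ideals of
$\OG$ are the $C_0(U,\Oi)$, so $\OG$ is subordinate to $\cF\otimes\OG$.
Lemmas~\ref{lem nuclear} and~\ref{lem induced}(2) give
\[
\Lambda\OG\prec\Lambda(\cF\otimes\OG)^\infty\cong\cF\otimes\cH\otimes\OG .
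\]
Put $w_m(\zeta\otimes\eta\otimes x)=s_\zeta s_{\tau^m\eta}x$, for $\zeta$ of
finite degree involving finitely many summands. The first hypothesis of
Lemma~\ref{lem coeff} follows from \eqref{eq shift}. The second holds with
equality for large $m$, because $G$ preserves the summands and commutes with
$\tau$. So $\cF\otimes\cH\otimes\OG\prec\OG$.
\end{proof}

\section{Main Theorem}\label{sec main}

This section is devoted to the following result.

\begin{thm}\label{thm main}
Suppose $G$ is a second countable locally compact Hausdorff groupoid with a
Haar system, and $A$ and $B$ are nuclear amenable systems.
\begin{enumerate}
\item If $A$ and $B$ are absorbing systems over $Y$, then every invertible
element of $KK^G(Y;A,B)$ is the class of a tight equivariant imprimitivity
bimodule.
\item $[A][\OG]=[B][\OG]$ in $S(G)$ if and only if $A$ and $B$ are
ideal-related $KK^G$-equivalent.
\item $[A][\OG]=[A]$ if and only if $A$ is absorbing.
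\end{enumerate}
\end{thm}

Items (2) and (3) will follow from item (1). For item (1) we show that every
Kasparov class contains a proper tight correspondence, which is unique up to
isomorphism in $\cC$. Both facts depend on the next proposition.

\subsection{Domination}
\begin{prop}\label{prop dom}
Let $A$ be nuclear and amenable and let $B$ be absorbing. Let $M$ be a proper
correspondence and $F$ a $G$-correspondence with $M\prec_0F$. Then there is a
quasi-invariant approximate unit $h=(h_n)$ of $\K(F)$ with the following
property. For every $G$-correspondence $E$ subordinate to $M$ and every
positive $y\in\cJ(E)$, there is $T\in\cJ(E,F)$ with $T^*T=y$ and $hT=T$.
\end{prop}

\begin{proof}
Let $(\xi_n)$ witness amenability. Fix $n$ and put $\epsilon=1/n$. We first
make three choices that do not depend on $E$.

Choose a positive contraction $c\in s^*A$ with $\|c\xi_n-\xi_n\|<\epsilon$.

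Since $M$ is proper, we can multiply a sequence implementing $M\prec_0F$ by a
slowly growing approximate unit of $A$. This gives contractions
$t_j\in\Lc(M,F)$ with $[a,t_j]\to0$ and $(1-t_j^*t_j)a\to0$ in norm for all
$a\in A$. The same then holds for $s^*t_j$ and all elements of $s^*A$. Now
$[a,\Lambda t_j]c=a[\Lambda t_j,c]+[ac,\Lambda t_j]$, and $ac\in s^*A$. So some
$t=t_j$ satisfies
\[
\|(1-\Lambda(t^*t))c\|<\epsilon\quad\text{and}\quad
\|[a,\Lambda t]c\|<\epsilon\quad\text{for }a\in\Sigma_n .
\]

The operator $(s^*t)c$ from $s^*M$ to $s^*F$ is compact. For $k\in\K(F)$, the
operator $k\otimes1$ on $F\otimes_B\Lambda B=\Lambda F$ acts pointwise by
$V_\gamma\inv k(r(\gamma))V_\gamma$. This tends to $1$ strongly on $s^*F$ along
an approximate unit. So we can choose $h_n$, as late as we wish in a given
quasi-invariant approximate unit, with
\[
\|(1-h_n\otimes1)(\Lambda t)c\|<\epsilon .
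\]

Now let $E$ and $y$ be given, with $\|y\|\le1$. Represent $y^{1/2}$ by compact
contractions $y_n$. The maps $J_n\eta=\xi_n\otimes\eta$ define an isometry in
$\cC(E,\Lambda E)$. Put $R_0=J_ny_n$; it is compact and
$\|(1-c)R_0\|<\epsilon$. By Lemmas~\ref{lem nuclear}, \ref{lem induced}(2)
and~\ref{lem basic}(1), there is a contraction $S\in\Lc(E,M)$ such that
$R_1=(\Lambda S)R_0$ satisfies, for $j\le n$,
\[
\|R_1^*R_1-R_0^*R_0\|\le\epsilon,\quad d_j(R_1)\le d_j(R_0)+\epsilon,\quad
\|(1-c)R_1\|\le2\epsilon .
\]
Put $R_2=(\Lambda t)R_1$. Our choices of $t$ and $h_n$ give
\[
\|R_2^*R_2-R_0^*R_0\|\le4\epsilon,\quad d_j(R_2)\le d_j(R_0)+6\epsilon,\quad
\|(1-h_n\otimes1)R_2\|\le3\epsilon .
\]
Finally, let $(w_i)$ implement $\Lambda B\prec B$, and put
$T_n=(1\otimes w_i)R_2\in\K(E,F)$. By Lemma~\ref{lem basic}, for large $i$,
\[
\|T_n^*T_n-R_0^*R_0\|\le5\epsilon,\quad d_j(T_n)\le d_j(R_0)+7\epsilon,\quad
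\|(1-h_n)T_n\|\le4\epsilon .
\]
The sequence $T=(T_n)$ has the required properties.
\end{proof}

In particular, suppose $H$ is a proper $G$-correspondence and $E$ is
subordinate to $H$. Taking $M=F=H$, we see that $1_H$ is a full properly
infinite projection in $\cJ(H\oplus E)$. Taking $y$ to be a quasi-invariant
approximate unit, we see that $E\prec H$.

For the next three subsections, $A$ and $B$ are nuclear systems over $Y$, with
$A$ amenable and $B$ absorbing.

\subsection{An embedding theorem}
\begin{prop}\label{prop embed}
There is a proper tight $G$-correspondence $H$ from $A$ to $B$ with
$H\oplus H\cong H$.
\end{prop}

\begin{proof}
It suffices to construct a proper tight $G$-correspondence. Indeed, we can then
do so for $A\otimes\Ot$ and restrict to $A$, and the generators of $\Ot$ give
$H\oplus H\cong H$.

Theorem~\ref{thm quoted}(1) gives a homomorphism
\[
A\to A\otimes\Ot\otimes\K\cong B\otimes\Ot\otimes\K\to
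B\otimes\Oi\otimes\K\cong B\otimes\K
\]
under which $A_U$ generates $B_U\otimes\K$. It is $C_0(\go)$-linear by the
Dauns--Hofmann theorem. So it defines a proper tight correspondence $M$, which
need not be equivariant. Put $F=\Lambda M$. By Lemma~\ref{lem induced}, $F$ is
tight and $M\prec_0F$.

Let $h$ be as in Proposition~\ref{prop dom}, and apply that proposition to
$h\oplus h\in\cJ(F\oplus F)$. We get $X_1,X_2\in\cJ(F)$ with
$X_i^*X_j=\delta_{ij}h$ and $hX_i=X_i$. Then $v=X_1+(1-h)^{1/2}$ is an isometry
in $\cC(F)$, and $q=1-vv^*$ lies in $\cJ(F)$. Also $v^*X_2=0$, so $qX_2=X_2$.
If $T^*T=y$ and $hT=T$, then $(X_2T)^*q(X_2T)=y$. Hence $q$ is full in
$\cJ(F)$, and the case $y=q\oplus q$ shows that $q$ is properly infinite. By
Theorem~\ref{thm quoted}(3), there is a full properly infinite projection
$p=(p_n)$ with $[p]=0$ in $K_0(\cJ(F))$.

Passing to a subsequence defines a surjective endomorphism of $\cJ(F)$. So all
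subsequences of $p$ are full and properly infinite with trivial class, and any
two are equivalent. Let $n$, a finite set $\Omega\subset A$ and $\epsilon>0$ be
given. We claim that for all sufficiently large $l$ and $m$ there is a compact
contraction $S$ such that
\[
d_n(S),\quad\|[a,S]\|,\quad\|(S^*S-p_l)a\|,\quad\|(SS^*-p_m)a\|,\quad
\|(SS^*S-S)a\|
\]
are less than $\epsilon$ for $a\in\Omega$. Otherwise, the pairs $(l,m)$ for
which this fails would give two inequivalent subsequences.

Arrange that $d_n(e_n)\le2^{-n}$, and that $\|e_na-a\|\le2^{-n}$ for
$a\in\Sigma_n\cup\{e_{n-1}\}$. After passing to a subsequence of $p$, we obtain
operators $S_n$ as above for $(l,m)=(n,n+1)$, $\epsilon=2^{-n}$ and
$\Omega=\Sigma_n\cup\{e_{n-1},e_n\}$. Put $T_n=S_ne_n$. Up to errors of order
$2^{-n}$ we have, for $a\in\Sigma_n$,
\begin{gather*}
T_{n+1}^*T_{n+1}T_n\approx e_{n+1}p_{n+1}e_nS_n\approx
e_{n+1}S_nS_n^*S_ne_n\approx T_n,\\
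T_{n+1}T_naT_n^*\approx T_{n+1}p_{n+1}a\approx
S_{n+1}S_{n+1}^*S_{n+1}a\approx T_{n+1}a .
\end{gather*}
So Lemma~\ref{lem limit} gives a proper admissible $L$.

Since $p$ is full, $h$ is a limit of finite sums $\sum_iz_i^*pz_i$ with
$z_i\in\cJ(F)$. Let $a\in A_U$ and $\xi\in F$. Then
$\ip{\xi}{a\xi}=\lim_n\ip{\xi}{h_na\xi}$ is approximated by the elements
$\sum_i\ip{\iota_nz_{i,n}\xi}{\pi(a)\iota_nz_{i,n}\xi}$ of $L[A_U]$. Thus
$B_U=F[A_U]\subset L[A_U]$. The nondegenerate part $\overline{AL}$ is proper
and tight.
\end{proof}

\subsection{Existence}
\begin{prop}\label{prop exist}
Every $x\in KK^G(Y;A,B)$ is the class of a proper tight $G$-correspondence.
\end{prop}

\begin{proof}
Let $H$ be as in Proposition~\ref{prop embed}, so that $[H]=0$. Put
$N=H^\infty$. We first represent $x$ by a cycle of the form $(N,N,T)$.

Start with a cycle on $E_+$ and $E_-$, and put $F=(E_+\oplus E_-)^\infty$.
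Adding $(F,F,1)$ gives a cycle of the form $(F,F,T_0)$. Let $(h_n)$ be a
quasi-invariant approximate unit of $\K(F)$, with $h_0=0$, and put
$g_n=(h_n-h_{n-1})^{1/2}$. By passing to a subsequence of $(h_n)$ and
approximating the square root by polynomials, we can make $d_n(g_n)$ summable.
Since $F\prec H$, there are contractions $S_n\in\Lc(F,H)$ for which
$d_n(S_ng_n)$ and $\|(1-S_n^*S_n)g_n\|$ are summable. The column
$W=(S_ng_n)_n$ is a contraction in $\Lc(F,N)$. The operators $1-W^*W$, $[a,W]$
and $f\delta(W)$, for $a\in A$ and $f\in C_c(G)$, are compact.

Let $W_t=(\cos t,\,W\sin t):F\to F\oplus N$. Then
$W_tT_0W_t^*+1-W_tW_t^*$ is an operator homotopy from $T_0\oplus1$ to
$1\oplus T$, where $T=WT_0W^*+1-WW^*$. So $x=[N,N,T]$.

As $H\oplus H\cong H$, there are isometries $s_i$ on $H$ with orthogonal ranges
that commute with $A$ and $G$. We use $(\xi_i)\mapsto\sum s_i\xi_i$ to regard
$N$ as a closed invariant sub-bimodule of $H$. It need not be complemented. A
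compact operator $k$ on $N\oplus N$ has a canonical compact extension
$\widehat k$ to $N\oplus H$. Suppose that $k$ is only \emph{locally compact},
meaning that $ak$ and $ka$ are compact for all $a\in A$. Then $\widehat{ke_n}$
and its adjoint converge on every vector $a\xi$, and we let $\widehat k$ be the
strong limit. It has range in $N\oplus N$ and is determined by
$\ip{\widehat k\xi}{\eta}=\ip{\xi}{k^*\eta}$ for $\eta\in N\oplus N$. Thus
$k\mapsto\widehat k$ is a $*$-homomorphism, and it respects multiplication by
operators which, together with their adjoints, preserve $N\oplus N$. The same
applies after pulling back along $r$.

Let $Q$ be the projection of $N\oplus H$ onto $H$. Let $S:N\to N\oplus N$ be
the isometry $((1-T^*T)^{1/2},\,T)$. Because $T$ defines a cycle, on
$N\oplus N$ the operator $SaS^*-Qa$ is compact and $SS^*-Q$ is locally compact.
Likewise $\gamma\mapsto SV_\gamma S^*V_\gamma\inv-Q$ is locally compact with
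respect to $r^*A$. So on $N\oplus H$ we may define
\begin{gather*}
P=Q+(SS^*-Q)^\wedge,\qquad\pi(a)=Qa+(SaS^*-Qa)^\wedge,\\
V'_\gamma=QV_\gamma+(SV_\gamma S^*-QV_\gamma)^\wedge .
\end{gather*}
Each of these has the form $y+(z-y)^\wedge$. Sums, products and adjoints of
such operators are computed on $y$ and $z$ separately. Hence $P$ is a
projection and $(\pi,V')$ is a covariant pair on $E=P(N\oplus H)$. It is
nondegenerate, since $\pi(e_n)a\to Pa$ for all $a$. It is proper because $H$
is. It is admissible because, for $a\in A_U$, both terms of $\pi(a)$ have range
in $(N\oplus H)B_U$.

The cycle $(E,H,Q|_E)$ has class $[E]-[H]=[E]$, since both modules are proper.
It restricts to a cycle on the invariant submodules $SN$ and $N$, and this
restriction is isomorphic to $(N,N,T)$. In each of the four operators in the
definition of a cycle, the $y$-terms cancel. So these operators are the
canonical extensions of the corresponding compact operators for $T$. It follows
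that $Q|_E$ defines a cycle on the modules
\[
\{\xi\in E[0,1]:\xi(0)\in SN\}\quad\text{and}\quad
\{\xi\in H[0,1]:\xi(0)\in N\}.
\]
This homotopy shows that $x=[E]$. Finally $E\oplus H$ is proper and tight and
has class $x$.
\end{proof}

\subsection{Uniqueness}
\begin{prop}\label{prop unique}
Let $E$ and $E'$ be proper tight $G$-correspondences with $[E]=[E']$ in
$KK^G(Y;A,B)$. Then $\cC(E,E')$ contains a unitary.
\end{prop}

\begin{proof}
For admissible $N$, Proposition~\ref{prop dom} shows that $\cC(E)$ is a full
corner of $\cJ(E\oplus N)$. So there is a canonical map
\[
\kappa:K_0(\cJ(N))\to K_0(\cJ(E\oplus N))\cong K_0(\cC(E)).
\]
The projections $1_E$ and $1_{E'}$ are full and properly infinite in
$\cJ(E\oplus E')$. By Theorem~\ref{thm quoted}(3), it suffices to show that
$\kappa[1_E]=\kappa[1_{E'}]$. Since $B[0,1]$ is absorbing, there is a similar
map $\kappa$ for $E[0,1]$, and it commutes with evaluation.

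Let $(F_+,F_-,T)$ be a nondegenerate admissible homotopy from $(E,0,0)$ to
$(E',0,0)$. The operators $e_n[a,T]$ and $fe_n\delta(T)$, for $f\in C_c(G)$,
are compact. So if $h_n$ runs fast enough through a quasi-invariant approximate
unit of $\K(F_-)$, then
\[
X_n=(1-h_n)e_nT
\]
defines a contraction $X\in\cC(F_+,F_-)$. It is unitary modulo $\cJ$. Let $P$
be the range projection of the isometry
$((1-X^*X)^{1/2},\,X):F_+\to F_+\oplus F_-$. Then $P-1_{F_-}\in\cJ$, so this
pair of projections has a difference class in $K_0(\cJ(F_+\oplus F_-))$. Let
$z\in K_0(\cC(E[0,1]))$ be its image under $\kappa$. At the endpoints $F_-$
vanishes, so $z$ evaluates there to $\kappa[1_E]$ and $\kappa[1_{E'}]$.

It remains to show that the two evaluations agree on $K_0(\cC(E[0,1]))$. By
Theorem~\ref{thm quoted}(3), we need only consider a projection
$p\in\cC(E[0,1])$. Represent it by continuous functions $p_n:[0,1]\to\K(E)$.
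For each $n$ choose $0=t_0<\dots<t_k=1$, depending on $n$, with
$\|p_n(t_i)-p_n(t_{i-1})\|<1/n$. The operators
\[
p_n(t_1)\oplus\dots\oplus p_n(t_{k-1})\oplus0\oplus\cdots
\]
define a projection $m\in\cJ(E^\infty)$, because the relevant norms of a direct
sum are maxima. The sequences $\bigoplus_{i<k}p_n(t_i)$ and
$\bigoplus_{i>0}p_n(t_i)$ define the same element of $\cJ(E^\infty)$. Permuting
summands, we see that $p(0)\oplus m$ is equivalent to $p(1)\oplus m$. Applying
$\kappa$ and cancelling $\kappa[m]$ gives $[p(0)]=[p(1)]$.
\end{proof}

\subsection{Morita equivalence}
Now let $A$ and $B$ be nuclear, amenable, absorbing systems over $Y$. Let $E$
be a proper tight $G$-correspondence whose class is invertible. Tightness makes
the left action injective, so we regard $A$ as a subalgebra of $\K(E)$.

\begin{lem}\label{lem unitary}
There are contractions $U_n\in\K(E)$ such that $\dist(U_nkU_n^*,A)\to0$ for all
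$k\in\K(E)$, and such that $(U_n)$ is a unitary homotopic to $1$ in $\cC(E)$.
\end{lem}

\begin{proof}
We first show that for any finite sets $\Omega_n\subset\K(E)$ there are compact
contractions $T_n$, forming a unitary in $\cC(E)$, with
$\dist(T_nkT_n^*,A)<1/n$ for $k\in\Omega_n$.

By Proposition~\ref{prop exist}, the inverse of $[E]$ is the class of a proper
tight $F$. Proposition~\ref{prop unique} gives unitaries
$u\in\cC(E\otimes_BF,A)$ and $v\in\cC(B,F\otimes_AE)$, which we represent by
contractions. Put $R_m=1\otimes v_m:E\to E\otimes F\otimes E$.
Lemma~\ref{lem basic}(3) applies to both $R_m$ and $R_m^*$. For
$k_1,k_2\in\K(E)$, the operator $k_1\otimes1\otimes1$ is compact. Hence both
$R_mk_1k_2$ and $(k_1k_2\otimes1\otimes1)R_m$ differ from
$(k_1\otimes1\otimes1)R_mk_2$ by norm null sequences. It follows that
$R_mkR_m^*\to k\otimes1\otimes1$ in norm for all $k\in\K(E)$. Put
\[
T_n=(u_l\otimes1)R_me_n\in\K(E,A\otimes_AE)=\K(E),
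\]
choosing first $m$ and then $l$ large. We can make $d_n(T_n)\le d_n(e_n)+1/n$,
and make $T_n^*T_n$ and $T_nT_n^*$ lie within $1/n$ of $e_n^2$. For
$k\in\Omega_n$ we can also make $T_nkT_n^*$ lie within $1/n$ of
$u_l(e_nke_n\otimes1)u_l^*\in\K(A)=A$. This proves the first claim.

Apply it to increasing sets $\Omega_n$ with dense union to get $T$, and then to
$\Omega_n=\{T_n^*\}$ to get $S$. Put $U_n=S_nT_n^*S_n^*T_n$. Since
$S_nT_n^*S_n^*$ is within $1/n$ of $A$, we have $\dist(U_nkU_n^*,A)\to0$ for
all $k$. As a commutator, $U$ has trivial class in $K_1(\cC(E))$.

Proposition~\ref{prop dom} gives $B\oplus B\prec B$. So there is an approximate
embedding $(W_m)$ of $E\oplus E$ in $E$ whose commutators with $\Lc(E)$ tend to
$0$ strongly. For each $n$ consider $W_m(e_l\oplus e_l)$, with first $l$ and
then $m$ large. These operators define two isometries $s_1,s_2\in\cC(E)$ with
orthogonal ranges that commute with $U$. Theorem~\ref{thm quoted}(4), with
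$p=s_1s_1^*$, shows that $U$ is homotopic to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
For item (1), represent the given class by a proper tight $E$, and take $U$
from Lemma~\ref{lem unitary}. Lift a path of unitaries from $1$ to $U$ to a
norm continuous path of sequences of compact contractions. This gives a unitary
$(\tilde U_n)$ in $\cC(E[0,1])$ with $\tilde U_n(0)=e_n$ and
$\tilde U_n(1)=U_n$.

We have $\tilde U_n^*\tilde U_n\to1$ strongly and
$\tilde U_na\tilde U_n^*\to a$ in norm. So we can recursively choose a
subsequence $(T_n)$ for which the sequences \eqref{eq summable} are summable.
Write $t_n=T_n(1)$, and let $(k_i)$ be dense in $\K(E)$. In the same recursion
we arrange that, for $i,j\le n$, there is $a\in A$ with
\begin{equation}\label{eq onto}
\|t_n\cdots t_jk_it_j^*\cdots t_n^*-a\|\le2^{-n}\quad\text{and}\quad
\|a-t_mat_m^*\|\le2^{-m}\ \text{ for }m>n .
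\end{equation}
This imposes finitely many conditions at each step. Lemma~\ref{lem limit} now
gives a proper admissible $L$ from $A$ to $B[0,1]$. Let $L_0$ and $L_1$ be its
endpoints, so that $[L_0]=[L_1]$.

The operators $T_n(0)$ are positive, so $\|(1-T_{n+1}(0))T_n(0)\|$ is summable.
Hence the products $T_m(0)\cdots T_n(0)$ converge in norm to operators $j_n$,
and $j_n-T_n(0)\to0$. Thus $j_n$ and $j_n^*$ tend to $1$ strongly, and
$\iota_n\xi\mapsto j_n\xi$ is an isomorphism of $G$-correspondences
$L_0\cong E$.

On $L_1$, the inequalities \eqref{eq onto} show that $\iota_jk_i\iota_j^*$ is
within $2^{-n}$ of $\iota_{n+1}a\iota_{n+1}^*$, and that this is within
$2^{-n}$ of $\pi(a)$. Therefore $\pi(A)=\K(L_1)$. Since
$\ip{\xi}{a\xi}=\lim\ip{\iota_n\xi}{\pi(a)\iota_n\xi}$, the correspondence
$L_1$ is tight. In particular $L_1$ is full and $\pi$ is injective. So $L_1$ is
an equivariant imprimitivity bimodule with $[L_1]=[E]$.

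For item (2), the systems $A\otimes\OG$ and $B\otimes\OG$ are nuclear and
amenable. By Proposition~\ref{prop model}, they are absorbing and ideal-related
$KK^G$-equivalent to $A$ and $B$. One implication therefore follows from (1).
Conversely, an equivariant imprimitivity bimodule is tight and invertible with
respect to its Rieffel homeomorphism.

For item (3), if $A$ is absorbing then (1) applies to $A$ and $A\otimes\OG$.
For the converse we show that absorption is Morita invariant. This is true of
$\Oi$-stability. If $E$ is an equivariant $A$--$B$ imprimitivity bimodule and
$\Lambda B\prec B$, then Lemma~\ref{lem basic}(3) gives
$\Lambda A\cong E\otimes\Lambda B\otimes E^*\prec E\otimes E^*\cong A$.
\end{proof}

Since $1_{A\otimes\Ot}=0$ in $KK^G(Y;A\otimes\Ot,A\otimes\Ot)$, we get the
groupoid version of the main theorem of \cite{PS}.

\begin{cor}
Nuclear amenable systems $A$ and $B$ satisfy
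$[A\otimes\Ot][\OG]=[B\otimes\Ot][\OG]$ if and only if $\Prim A$ and $\Prim B$
are equivariantly homeomorphic over $\go$.
\end{cor}

\section{Bundles over the classifying space}\label{sec BG}

In this section $G$ is amenable, so $[\OG]$ is an idempotent by
Theorem~\ref{thm main}. Call a system a \emph{simple field} if it is nuclear
and is a continuous field over $\go$ with nonzero simple fibres. Its primitive
ideal space is then $\go$. Put
\[
\Kir(G):=\{[A][\OG]:A\text{ is a simple field}\}\subset S(G).
\]
These are the classes of absorbing actions on continuous fields of Kirchberg
algebras. The next proposition identifies $\Kir(G)$. Its proof uses Kumjian's
construction \cite{Kum}, as \cite{Dad} does for spaces and \cite{Mey} for
groups.

\begin{prop}\label{prop range}
Passing to $KK^G$ is a bijection from $\Kir(G)$ onto the set of
$KK^G$-equivalence classes of nuclear systems that are continuous fields with
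nonzero fibres.
\end{prop}

\begin{proof}
Injectivity is Theorem~\ref{thm main}. Let $A$ be a system as in the statement.
By \cite[Th\'eor\`eme~3.3]{Bla} there is a correspondence $M$ from $A$ to
$C_0(\go)$ such that each $A(u)$ acts faithfully on $M(u)$. By
Lemma~\ref{lem induced}(1), $\Lambda M$ has the same property. Put
$E=(\Lambda M\otimes A)^\infty$, with $A$ acting on the left through
$\Lambda M$, and let $C=\cT(E)$. Then $C$ is nuclear \cite[Theorem~7.2]{Kat},
and it is $KK^G$-equivalent to $A$ by Lemma~\ref{lem Pimsner}.

Let $x\in\cT(E(u))$ be nonzero. Some coefficient $a=\ip{\zeta}{x\zeta'}$ is
nonzero. By \eqref{eq shift}, the ideal generated by $x$ contains
$\ip{E(u)}{aE(u)}$, which spans a dense subspace of $A(u)$. So $\cT(E(u))$ is
simple. The fibre $C(u)$ is a quotient of this algebra and acts nontrivially on
$\cF(u)$. Hence it is simple and acts faithfully there. Thus
$\|c(u)\|=\sup\{\|(c\zeta)(u)\|:\zeta\in\cF,\ \|\zeta\|\le1\}$. This is lower
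semicontinuous because $A$ is a continuous field. So $C$ is a simple field, and
$[C][\OG]$ maps to the class of $A$.
\end{proof}

Let $Z$ be the space of positive measures on the fibres $G^u$ with total mass
in $(1/2,1]$, in the weak-$*$ topology. Let $p:Z\to\go$ be the anchor map. This
is the usual second countable locally compact model for the universal proper
$G$-space \cite{Tu}. Every second countable locally compact proper $G$-space
maps equivariantly to $Z$, and any two such maps are equivariantly homotopic.
We use the following form of Tu's theorem \cite{Tu}; see also \cite{PY}.

\begin{thm}[Tu]\label{thm Tu}
For amenable $G$ there is a nuclear $G\ltimes Z$-system $P$ that is a
continuous field over $\go$ and is $KK^G$-equivalent to $C_0(\go)$.
\end{thm}

Suppose the isotropy groups of $G$ have no nontrivial compact subgroups. Then
$G\ltimes Z$ is principal and proper. Let $q:Z\to BG:=G\backslash Z$ be the
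orbit map. By \cite[Theorem~5.2]{BG}, the map $q^*:S(BG)\to S(G\ltimes Z)$ is
an isomorphism whose inverse is given by the generalized fixed point algebra.
We obtain a homomorphism
\[
\Theta:S(G)\to S(BG),\qquad\Theta([A]):=[\Fix(p^*A)].
\]

\begin{thm}\label{thm DD}
Suppose $G$ is amenable and its isotropy groups have no nontrivial compact
subgroups.
\begin{enumerate}
\item $\Theta$ is injective on $\Kir(G)$.
\item Let $\cD$ be the section algebra of a locally trivial bundle over $BG$
whose fibre is a stable Kirchberg algebra $D$. Then
$[\cD]\in\Theta(\Kir(G))$. Its preimage is represented by an action on a
locally trivial bundle over $\go$ with fibre $D$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $P$ be as in Theorem~\ref{thm Tu}. For item (1), suppose $A$ and $B$ are
absorbing simple fields with $[p^*A]=[p^*B]$. Tensoring with $P$ over $Z$ gives
$[A\otimes P]=[B\otimes P]$ in $S(G)$. So $A$ and $B$ are $KK^G$-equivalent,
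and $[A]=[B]$ by Theorem~\ref{thm main}.

For item (2), put $A_0=q^*\cD\otimes_ZP$. Over each small open subset of $Z$,
this algebra is the tensor product of $D$ with an ideal of $P$. Hence $A_0$ is
nuclear and is a continuous field over $\go$ with nonzero fibres. By
Proposition~\ref{prop range}, it is $KK^G$-equivalent to a simple field $A$.

The two projections $Z*Z\to Z$ are equivariantly homotopic. So the two
pull-backs of $\cD$ to $G\backslash(Z*Z)$ are isomorphic, and the two
pull-backs of $q^*\cD$ to $Z*Z$ are equivariantly isomorphic. Tensor this
isomorphism over $Z*Z$ with $p^*P$. We get an isomorphism of
$G\ltimes Z$-systems
\[
p^*A_0\cong q^*\cD\otimes_Zp^*P .
\]
Pull-backs and tensor products with nuclear systems preserve $KK$-equivalences
\cite{LG}. So the simple fields $p^*A$ and $q^*\cD$ are
$KK^{G\ltimes Z}$-equivalent. Since $\mathcal{O}_{G\ltimes Z}=p^*\OG$,
Theorem~\ref{thm main} for $G\ltimes Z$ gives
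\[
[p^*(A\otimes\OG)]=[q^*\cD][\mathcal{O}_{G\ltimes Z}].
\]

The range fibres of $G\ltimes Z$ are the fibres of $q$. So $L^2(G\ltimes Z)$ is
the pull-back of a full Hilbert $C_0(BG)$-module, and
$\mathcal{O}_{G\ltimes Z}\cong q^*C_0(BG,\Oi)$. Also $\cD$ is the closed sum of
countably many $\Oi$-stable ideals, so $\cD\otimes\Oi\cong\cD$ over $BG$. The
right side above is therefore $[q^*\cD]$, and $\Theta([A][\OG])=[\cD]$.

Finally, an equivariant map $G\to Z$ restricts to a section $\sigma$ of $p$. So
$A\otimes\OG$ is Morita equivalent over $\go$ to $\sigma^*q^*\cD$. By the
Brown--Green--Rieffel theorem, $A\otimes\OG\otimes\K$ is locally trivial with
fibre $D$.
\end{proof}

\begin{cor}\label{cor etale}
Let $G$ be an amenable \'etale groupoid with torsion-free isotropy groups, and
let $D$ be a stable Kirchberg algebra. Then $\Theta$ induces a bijection
\[
\left\{\begin{array}{c}\text{classes in $S(G)$ of absorbing actions}\\
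\text{on locally trivial bundles with fibre $D$}\end{array}\right\}
\longrightarrow[BG,B\Aut(D)].
\]
If $G$ is principal, the word ``absorbing'' can be omitted.
\end{cor}

\begin{proof}
The map $q$ is a local homeomorphism, so $\Fix(p^*A)$ is locally trivial when
$A$ is. Let $\cD$ be as in Theorem~\ref{thm DD}. The fibrewise Hilbert module
unitaries $D\to D^\infty$ form a locally trivial bundle over $BG$. Its fibre is
the unitary group of $M(D)$, which is contractible in the strict topology. So
it has a section, and $\cD$ is stable. Hence two such algebras are Morita
equivalent over $BG$ only if the bundles are isomorphic. The isomorphism
classes of these bundles form $[BG,B\Aut(D)]$, so Theorem~\ref{thm DD} gives
the bijection. The last assertion is Proposition~\ref{prop principal}.
\end{proof}

\begin{rmk}
For $D=\Oi\otimes\K$, the space $B\Aut(D)$ is an infinite loop space whose
product is given by the tensor product of bundles \cite{DP}. As $\Theta$ is
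multiplicative, the classes in Corollary~\ref{cor etale} then form a subgroup
of $S(G)$ with identity $[\OG]$. It is isomorphic to the Dadarlat--Pennig
cohomology group $E^1_{\Oi}(BG)$. The corresponding statement for $\Br(G)$ and
$H^3(BG;\mathbb{Z})$ is false, since $\Br(\mathbb{Z}^2)=\mathbb{T}$.
\end{rmk}

\appendix
\section{Principal \'etale groupoids}

\begin{prop}\label{prop principal}
If $G$ is principal and \'etale, then every system $(B,\beta)$ with
$B\cong B\otimes\Oi$ is absorbing.
\end{prop}

\begin{proof}
Fix a finite set $\Omega\subset B$ and a compact set $K\subset G\setminus\go$.
Let $e\in B$ be a compactly supported positive contraction that is nearly a
unit for $\Omega$. We construct $v\in B$ with $v^*v=e^2$ that nearly commutes
with $\Omega$, and such that $v(r(\gamma))^*\beta_\gamma(v(s(\gamma)))$ is
uniformly small on $K$.

Cover $K$ by finitely many compact sets $C_l$, each inside an open bisection
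$N_l$. Choose nonnegative $f_1,\dots,f_k\in C_c(\go)$ with $\sum f_i^2\le1$,
and with equality on $\supp e$. Since $r\neq s$ on $K$, we can take the
supports so small that $f_i(r(\gamma))f_i(s(\gamma))=0$ on $K$. We can also
ensure that $\supp f_j\subset s(N_l)$ whenever $\supp f_j$ meets $s(C_l)$. Put
$x_i=s_if_i$, where the $s_i\in M(B)$ are nearly central isometries with
orthogonal ranges. Then $x_i^*x_j=\delta_{ij}f_i^2$.

Consider in turn each triple $(i,j,l)$ with $i\ne j$ and
$\supp f_j\subset s(N_l)$. Define $c\in B$, supported in $r(N_l)$, by
\[
c(r(\gamma))=(x_ie)(r(\gamma))^*\beta_\gamma((x_je)(s(\gamma)))
\qquad(\gamma\in N_l).
\]
Take nearly central isometries $t_1,t_2\in M(B)$ with $t_1^*t_2=0$. Take
$g\in C_c(s(N_l))$ with $0\le g\le1$ and $g=1$ on $\supp f_j$. Define
$t\in M(B)$ by $t(s(\gamma))=g(s(\gamma))\beta_\gamma\inv(t_2(r(\gamma)))$ for
$\gamma\in N_l$. Replace $x_i$ by $x_it_1$ and $x_j$ by $x_jt$. This preserves
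the relations $x_i^*x_j=\delta_{ij}f_i^2$. Up to errors that we can make as
small as we wish, it replaces $c$ by $t_1^*ct_2\approx0$, keeps the $x_i$
nearly central, and does not increase the terms treated earlier. After the last
step, $v=\sum_ix_ie$ is as required.

Let $(v_n)$ be obtained by letting $\Omega$ and $K$ grow and the errors shrink.
Every Haar system on $G$ gives the same $\Lambda B$ up to isomorphism, so we
use counting measures. For compactly supported $\zeta\in s^*B$ put
\[
(w_n\zeta)(u)=\sum_{r(\gamma)=u}
\beta_\gamma\big(v_n(s(\gamma))\zeta(\gamma)\big).
\]
The coefficients in Lemma~\ref{lem coeff} are sums over pairs
$(\gamma,\gamma')$, with a bounded number of terms. For $\gamma\ne\gamma'$ the
element $\gamma\inv\gamma'$ stays in a compact subset of $G\setminus\go$, so
these terms tend to $0$ uniformly. The diagonal terms converge to the
coefficients of $\Lambda B$. Thus $\Lambda B\prec B$.
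\end{proof}

\end{document}
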